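\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}

\def\nt{\noindent}
\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bG{\mathbb G}\def\bP{\mathbb P}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cO{\mathcal O}
\def\fg{\mathfrak g}\def\fp{\mathfrak p}\def\fF{\mathfrak F}\def\fM{\mathfrak M}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
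\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Real}{Re}

\begin{document}

\title{Log Fano blow-ups along K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S\subset\bP^g$ be a K3 surface of any Picard number, embedded by a complete linear series $|H|$ with $H$ not divisible by two. We prove that the blow-up of $\bP^g$ along $S$ is log Fano, by studying the singularities of moduli spaces of self-dual Bridgeland-semistable objects. This gives finite generation and a vanishing theorem for all powers of the ideal of $S$. It also embeds the derived category of every Hilbert scheme of points on every projective K3 surface in that of a smooth rational log Fano variety of Picard number two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\bP^N$ be a smooth complex projective variety. The hypersurfaces of degree $j$ with multiplicity $k$ along $X$ are the sections of a line bundle on the blow-up of $\bP^N$ along $X$. One gains control of all these line bundles at once when the blow-up has the following property.

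\medskip

\nt {\bf Definition:} A smooth projective variety $Y$ is {\it log Fano} if there is an effective $\bQ$-divisor $\Delta$ such that $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is ample.

\medskip

\nt On such a variety:

\medskip

$\bullet$ the Cox ring is finitely generated \cite{BCHM}, and

\medskip

$\bullet$ nef line bundles have no higher cohomology, by Kawamata--Viehweg vanishing.

\medskip

For a curve embedded by a complete series of large degree, the birational geometry of the blow-up is governed by the flips of Thaddeus' spaces of stable pairs \cite{Tha}. Bertram interpreted these as log flips and asked for an analogue in higher dimension \cite{Ber}. Arcara and Bertram \cite[\S8]{AB} found the beginning of one for a K3 surface $S$ with $\Pic(S)=\bZ[H]$. Each point $\xi$ of
$$\bP^g=\bP\big(H^0(S,\cO_S(H))^*\big)=\bP\big(\Ext^2(\cO_S(H),\cO_S)\big)$$
determines an extension in a tilted heart:
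$$0\to\cO_S[1]\to E_\xi\to\cO_S(H)\to0,$$
and the Mukai flops of the moduli space containing these objects restrict to birational transformations of $\bP^g$. Aravena \cite{Ara}, building on \cite{BM2} and on the study of antisymplectic involutions in \cite{FMOS}, showed that these transformations are standard flips leading to a smooth Fano or weak Fano variety. In particular the blow-up is log Fano when $\Pic(S)=\bZ[H]$. We remove the hypothesis on the Picard group.

\begin{thm}\label{main}
Let $S$ be a projective K3 surface and let $H$ be a very ample divisor with $H^2=2g-2$ and $H\notin2\Pic(S)$. Then the blow-up $Y$ of $\bP^g$ along $S$ is log Fano.
\end{thm}

Write $h$ for the hyperplane class on $Y$ and $D$ for the exceptional divisor. Since $\cO_Y(jh-kD)$ has the same cohomology as $\cI_S^k(j)$ for $k\ge0$, the two properties above give:

\begin{cor}\label{powers}
The ring $\bigoplus_{j,k\ge0}H^0(\bP^g,\cI_S^k(j))$ is finitely generated. If $S$ is cut out by quadrics, then
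$$H^i(\bP^g,\cI_S^k(j))=0\quad\text{for all } i>0 \text{ and all } j\ge2k\ge0.$$
\end{cor}

\nt For comparison, the general vanishing theorem of \cite{BEL} requires $j\ge2k+g-6$.

\medskip

Because $H$ may now be taken arbitrarily positive on a fixed surface, we also obtain:

\begin{thm}\label{hilb}
For every projective K3 surface $S$ and every $n\ge1$, there is a smooth rational log Fano variety $Y_n$ of Picard number two and a fully faithful functor
$$\cD(S^{[n]})\hookrightarrow\cD(Y_n)$$
between the bounded derived categories of coherent sheaves.
\end{thm}

Bondal has asked whether the derived category of every smooth projective variety embeds in that of a smooth {\it Fano} variety. We do not settle that question for these Hilbert schemes: Theorem \ref{hilb} is its log Fano version. The (weak) Fano hosts of \cite{Ara} are available for Picard number one, and for $n$ bounded in terms of the degree of $S$.

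\medskip

Here is the difficulty. The objects $E_\xi$ are self-dual, and all self-dual objects of the heart have the same phase for the stability conditions that respect the duality. So once $H$ can be written as a sum of effective classes, strictly semistable objects may occur throughout an interval of these stability conditions. The moduli spaces are then singular, and there is no chain of smooth flips to follow.

We therefore make no attempt to describe the walls. A Riemann--Roch computation singles out one stability condition at which the virtual anticanonical class is the nef class of Bayer and Macr\`i. The singularities of the moduli spaces are quotients of quadratic cones, and very ampleness of $H$ forces the volume form on each cone to have positive weight. This one inequality does two jobs. It shows that volume forms acquire no poles on a resolution, and it shows that the general $E_\xi$ survives every wall on the way to the anticanonical stability condition. We use Bu's moduli spaces of self-dual complexes \cite{Bu} and the formality theorem of \cite{CPZ}. The idea of studying singular moduli spaces on a K3 surface through quadratic cones goes back to O'Grady and to \cite{KLS}.

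\section{Self-Dual Stability Conditions on a K3 Surface}

Fix $S$ and $H$ as in Theorem \ref{main}, and put
$$a=\frac{H^2}8+1=\frac{g+3}4.$$
We twist Mukai vectors by $H/2$, writing
$$v(E)=\ch(E)\,e^{-H/2}\sqrt{\td(S)}=(r,c,s),\qquad c\in\tfrac12\Pic(S),$$
so that $-\chi(E,E')=\langle v(E),v(E')\rangle=c\cdot c'-rs'-r's$. For a subscheme $\Sigma\subset S$ of length $d$,
$$v(\cO_S)=(1,-H/2,a),\qquad v(\cI_\Sigma(H))=(1,H/2,a-d),$$
and the objects $E_\xi$ have Mukai vector
$$v:=(0,H,0).$$
The duality
$$\bD E:=R\mathcal Hom(E,\cO_S(H))[1]$$
sends $(r,c,s)$ to $(-r,c,-s)$.

\medskip

\nt {\bf The Heart:} Choose an ample $\bQ$-divisor $\omega$ close to $H$ such that every non-zero $c\in\frac12\Pic(S)$ with $c^2\ge-2$ satisfies:
$$(*)\qquad \omega\cdot c\ne0,\qquad\text{and}\qquad \omega\cdot c>0\ \Rightarrow\ H\cdot c\ge0.$$
This is possible because the hyperplanes $c^\perp$ are locally finite in the positive cone. Let $\cA$ be the tilt of the category of coherent sheaves at the $\omega$-slope $\omega\cdot H/2$.

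\medskip

\nt {\bf The Charges:} For $t>0$, put
$$Z_t(E)=(tr-s)+i\,\omega\cdot c.$$

\begin{lem}\label{exist}
For $t\ge\frac12$, the pair $\sigma_t=(Z_t,\cA)$ is a stability condition in Bridgeland's distinguished component, and $\bD$ preserves the (semi)stable objects of phase $\frac12$.
\end{lem}

\begin{proof}
Up to rescaling the imaginary part, $Z_t$ is Bridgeland's charge for the $B$-field $H/2$ and the multiple of $\omega$ of square $2t$. By \cite[Lemma 6.2 and \S11]{Bri}, it suffices to show that no spherical sheaf of positive rank has $Z_t\in\bR_{\le0}$. Such a sheaf would have $\omega\cdot c=0$, $s\ge tr>0$ and $c^2=2rs-2>-2$. Then $c=0$ by $(*)$, so $1=rs\ge r^2/2$. Hence $r=1$ and $c_1=H/2$, contrary to our hypothesis. The statement about $\bD$ is \cite[Proposition 2.11]{BM2}, followed by a twist and a shift.
\end{proof}

From now on, {\it $t$-(semi)stable} means $\sigma_t$-(semi)stable {\bf of phase $\frac12$}. Thus a $t$-semistable object $E$ has $\Real Z_t(E)=0$, and $\Real Z_t(F)\ge0$ for all subobjects $F\subset E$ in $\cA$. If $v(E)=v$, then each stable factor of $E$ has a Mukai vector
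$$(r,c,tr)\quad\text{with}\quad c^2-2tr^2\ge-2,\qquad 0<\omega\cdot c\le\omega\cdot H.$$
Only finitely many Mukai vectors have this form for some $t\in[\frac12,a]$. Call $t$ {\it critical} if $t=\frac12$ or if one of them with $r\ne0$ occurs at $t$. Stability and semistability of objects of class $v$ are constant between consecutive critical values, and semistability persists at the endpoints. Both conditions are open in families \cite{Tod}. Critical values are rational, and we only use rational $t$.

Very ampleness enters through the next estimate.

\begin{lem}\label{connected}
Let $t\ge\frac12$, and let $F$ be a stable factor of a strictly $t$-semistable object of class $v$. Write $v(F)=(r,c,tr)$ and $m_F=\langle v(F),v-v(F)\rangle$. Then
$$H\cdot c\ge0\quad\text{and}\quad m_F\ge2.$$
If $r=0$, then $c$ is the class of an effective curve and $m_F\ge3$.
\end{lem}

\begin{proof}
By $(*)$, every stable factor has $H\cdot c\ge0$. These numbers add up to $H^2$, so $0\le H\cdot c\le H^2$. Also $c\ne0,H$, since $0<\omega\cdot c<\omega\cdot H$. The Hodge index theorem now gives $c^2<H\cdot c$. So if $r\ne0$, the integer
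$$m_F=H\cdot c-c^2+2tr^2$$
exceeds $1$.

Suppose $r=0$. Then $c$ is integral, and it is effective by Riemann--Roch. Put $c'=H-c$, so that
$$m_F=c\cdot c'=H\cdot c-c^2=H\cdot c'-c'^2.$$
Let $b$ be one of the non-zero classes $c,c'$. We have $H\cdot b\ge0$.

If $b^2\le-4$, then $m_F\ge4$. If $b^2=-2$, then $H\cdot b\ge1$ because $H$ is ample, so $m_F\ge3$. If $b^2=0$, then $h^0(b)\ge2$. As $S\subset\bP^g$ is not covered by lines or conics, $m_F=H\cdot b\ge3$. Finally, if both squares are positive, then $c\cdot c'\ge\sqrt{c^2c'^2}\ge2$. Equality throughout would force $c=c'$, and then $H=2c$.
\end{proof}

\section{Some Self-Dual Objects}

\begin{defi}
A {\it self-dual object} of sign $\epsilon=\pm1$ is an object $E$ together with an isomorphism $\beta:E\to\bD E$ such that $\bD\beta=\epsilon\beta$ under biduality.
\end{defi}

If $E_1,E_2$ are self-dual of signs $\epsilon_1,\epsilon_2$, then each $x\in\Ext^j(E_1,E_2)$ has an adjoint $x^\dagger\in\Ext^j(E_2,E_1)$. The rules are:
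$$(xy)^\dagger=(-1)^{|x||y|}y^\dagger x^\dagger,\qquad x^{\dagger\dagger}=\epsilon_1\epsilon_2\,x,\qquad \tr(z^\dagger)=-\tr(z),$$
where $z\in\Ext^2(E_1,E_1)$ and the trace takes values in $H^2(\cO_S)\cong\bC$. The last sign comes from the odd shift in $\bD$.

For a self-dual object $E$, write
$$\RHom(E,E)=\fg\oplus\fp,$$
where $\dagger=-1$ on $\fg$ and $\dagger=+1$ on $\fp$, and let $\fg^j,\fp^j$ be the cohomology groups. The deformations of $(E,\beta)$ are governed by $\fg$.

\begin{lem}\label{lagr}
{\rm (a)} Serre duality identifies $\fg^j$ with $(\fp^{2-j})^*$. In particular, if $E\in\cA$ has class $v$, then
$$\dim\fg^1=\tfrac12\dim\Ext^1(E,E)=g-1+\dim\End(E).$$

\nt {\rm (b)} If $E_1,E_2$ are self-dual of opposite signs, then $\chi(E_1,E_2)$ is even.
\end{lem}

\begin{proof}
If $x,y$ have complementary degrees and lie in the same eigenspace, then
$$\tr(xy)=-\tr((xy)^\dagger)=-(-1)^{|x||y|}\tr(yx)=-\tr(xy).$$
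So $\fg$ and $\fp$ are isotropic, which gives (a). For (b), the pairing $\tr(xy^\dagger)$ between $\Ext^j(E_1,E_2)$ and $\Ext^{2-j}(E_1,E_2)$ is perfect. For $j=1$ the rules give $\tr(xy^\dagger)=\epsilon_1\epsilon_2\tr(yx^\dagger)$, so it is alternating.
\end{proof}

There are two basic families of self-dual objects of class $v$:

\medskip

$\bullet$ the extensions $E_\xi$ for $\xi\in\bP^g$, and

\medskip

$\bullet$ the sheaves $\cO_C(H)$ for $C\in|H|$.

\medskip

\nt Indeed, $\bD$ exchanges $\cO_S[1]$ and $\cO_S(H)$ and changes the extension classes at most by a sign. In each family the objects are simple and pairwise non-isomorphic. So $\beta$ is unique up to a scalar, and its sign is constant along the family.

\begin{defi}
A self-dual object is {\it skew} if it has the same sign as the objects $E_\xi$.
\end{defi}

\begin{lem}\label{start}
{\rm (a)} If $\omega$ is close enough to $H$, then every $E_\xi$ is $t$-stable for $t$ slightly smaller than $a$.

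\smallskip

\nt {\rm (b)} If $\xi$ lies in the span of a finite subscheme $\Sigma\subset S$, then $\cI_\Sigma(H)$ is a subobject of $E_\xi$ in $\cA$.
\end{lem}

\begin{proof}
For $\omega=H$ and $t=a>1$, the objects $\cO_S(H)$ and $\cO_S[1]$ are stable, being (shifts of) line bundles of $H$-discriminant zero \cite[Corollary 3.11]{BMS}. They remain stable for nearby $\omega$, and both have phase $\frac12$. A non-split extension of them is stable on the side of the wall where the subobject has the smaller phase. Since $\Real Z_t(\cO_S[1])=a-t$, this proves (a).

In (b), the class $\xi$ vanishes on $H^0(\cI_\Sigma(H))=\Ext^2(\cI_\Sigma(H),\cO_S)^*$. So the inclusion $\cI_\Sigma(H)\to\cO_S(H)$, which is injective in $\cA$, lifts to $E_\xi$.
\end{proof}

We fix $\omega$ so that (a) holds.

\section{Families and Degrees}

Let $B$ be a smooth projective curve, and let $\cE\in\cD(S\times B)$ be a family of objects of class $v$. For a stability condition $\sigma$ whose charge satisfies $Z(v)\in i\bR_{>0}$, put
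$$\lambda_\sigma(\cE)=\Real Z(R\pi_{S*}\cE),$$
and abbreviate $\lambda_{\sigma_t}$ to $\lambda_t$. This number is unchanged when $\cE$ is twisted by a line bundle from $B$. It is multiplied by the degree under finite base change, and it is linear in $Z$. Up to a positive factor it is the degree of the Bayer--Macr\`i class, and we recall from \cite[Lemma 3.3 and Theorem 1.3]{BM1}:

\medskip

$\bullet$ If all fibers of $\cE$ are $\sigma$-semistable, then $\lambda_\sigma(\cE)\ge0$, with equality exactly when the general fibers are S-equivalent.

\medskip

$\bullet$ If $\sigma$ is generic for $v$ in the distinguished component, then the coarse moduli space $M_\sigma(v)$ is projective, and $\lambda_\sigma$ is the degree of an ample class on it.

\medskip

The second statement does {\bf not} apply to $\sigma_t$, which need not be generic for any $t$.

\begin{ex}
The universal extension has subobject $\cO_S[1]\boxtimes\cO_{\bP^g}(1)$ and quotient $\cO_S(H)\boxtimes\cO_{\bP^g}$. On a line in $\bP^g$ it therefore has $\lambda_t=a-t$. Likewise, the family $\cO_C(H)$ on a line in $|H|$ has $\lambda_t=-(a-t)$.
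\end{ex}

Among families with a given general fiber, the semistable ones have least degree:

\begin{lem}\label{least}
Let $\cE$ and $\cE'$ be isomorphic over the generic point of $B$. Suppose that the fibers of $\cE$ lie in the heart of $\sigma$, and that the fibers of $\cE'$ are $\sigma$-semistable of phase $\frac12$. Then $\lambda_\sigma(\cE)\ge\lambda_\sigma(\cE')$.
\end{lem}

\begin{proof}
After a twist, the isomorphism extends to a map $\cE'\to\cE$. Its cone is supported over finitely many points of $B$. Let $Q\in\cD(S)$ be the push-forward of the cone, so that
$$\lambda_\sigma(\cE)-\lambda_\sigma(\cE')=\Real Z(Q).$$
Choose a divisor $A$ on $B$ so large that its local equations act by zero on the cone. Restricting to $S\times A$ and pushing forward gives a triangle
$$\pi_{S*}(\cE'|_A)\to\pi_{S*}(\cE|_A)\to Q\oplus Q[1].$$
The first two terms are iterated extensions of fibers. So both lie in the heart, and the first is semistable of phase $\frac12$. It follows that $Q$ lies in the heart and is the kernel of the first map. Hence $\Real Z(Q)\ge0$.
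\end{proof}

For a family of self-dual objects, $\fg$ is a perfect complex on the base. The next computation explains the value $t=\frac12$.

\begin{pro}\label{GRR}
For a family $\cE$ of skew objects of class $v$ over $B$,
$$\deg\fg[1]=4\,\lambda_{1/2}(\cE).$$
The sheaves $\cO_C(H)$ are not skew.
\end{pro}

\begin{proof}
Let $\cE$ be self-dual of either sign. Using $\beta$, we identify $\fg[1]$ with the push-forward to $B$ of $\mathrm{Sym}^2\cE(-H)$ or of $\Lambda^2\cE(-H)$. Which one occurs depends only on the sign.

Put $x=\ch(\cE)e^{-H/2}$. Self-duality kills the components of $x$ of even codimension, so $x=x_1+x_3$. The two twisted squares have Chern characters
$$\tfrac12\big(x^2\pm(2x_1+8x_3)\big).$$
We have $\td(S)=1+2[\mathrm{pt}]$, and $x^2$ has only even components. With $\rho=\int x_1\cdot[\mathrm{pt}]$, Grothendieck--Riemann--Roch gives
$$\deg\fg[1]=\pm\Big(4\int x_3+2\rho\Big).$$
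On the other hand, $v(R\pi_{S*}\cE)$ has $r=\rho$ and $s=\int x_3+\rho$, so
$$4\lambda_{1/2}(\cE)=-\Big(4\int x_3+2\rho\Big).$$
Thus $\deg\fg[1]=\pm4\lambda_{1/2}(\cE)$, with a sign determined by the sign of $\cE$.

Now consider either of our two basic families over its projective space $\bP^g$. The objects are simple, so $\fg$ is globally defined. Its cohomology sheaves are a bundle $\fg^1$ of rank $g$ and a line bundle $\fg^2$ trivialized by the trace. The Kodaira--Spencer map $T_{\bP^g}\to\fg^1$ is generically an isomorphism, so $\deg\fg[1]>0$ on a general line. After passing to a double cover of the line and twisting, the family carries a global $\beta$, and the formula applies. By the Example, $\lambda_{1/2}$ is positive for the first family and negative for the second. Both assertions follow.
\end{proof}

\begin{cor}\label{parity}
{\rm (a)} If $F$ is skew with $v(F)=(0,c,0)$, then $H\cdot c$ is even.

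\smallskip

\nt {\rm (b)} Let $E$ be skew of class $v$, and let $E=\bigoplus E_j$ be the weight decomposition for a one-parameter group of isometries. This group acts on $\det\fg[1]$ with weight
$$4\sum_j j\,\Real Z_{1/2}(E_j).$$
\end{cor}

\begin{proof}
For (a), apply Lemma \ref{lagr}(b) to $F$ and $\cO_C(H)$. For (b), apply the Proposition to the family $\bigoplus E_j\boxtimes\cO_{\bP^1}(j)$.
\end{proof}

\section{Quadratic Cones}

Let $\fM_t$ be the stack of $t$-semistable objects of class $v$. The duality, with the skew sign, defines an action of $\bZ/2$ on $\fM_t$. Its fixed stack $\fF_t$ parametrizes the $t$-semistable skew objects. By \cite[\S4]{Bu}, $\fF_t$ has a proper good moduli space $N_t$. In particular, any map from a smooth projective curve to $N_t$ lifts to $\fF_t$ after a finite base change.

Taking fixed points in the derived moduli stack shows that $\fF_t$ is the truncation of a quasi-smooth derived stack with tangent complex $\fg[1]$. At a simple object $\fM_t$ is smooth, so $\fF_t$ is smooth of dimension $g$ there. The stable objects form a smooth open subspace $N_t^s\subset N_t$. Over it, the trace $\fg^2\cong\bC$ identifies $(\det\fg[1])^{-1}$ with the canonical bundle.

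\medskip

The closed points of $\fF_t$ are polystable objects. Indeed, a stable subobject $F\subset E$ of the same phase is either an orthogonal summand or isotropic, and in the second case $E$ degenerates to $F\oplus\bD F\oplus(F^\perp/F)$. So at a closed point we may write
$$E=\bigoplus_F F\otimes V_F,\qquad k_F=\dim V_F,$$
where the $F$ are distinct stable objects. There are three kinds of summand:

\medskip

$\bullet$ $F$ is skew and $V_F$ carries a symmetric form. Put $\epsilon_F=1$.

\medskip

$\bullet$ $F$ is self-dual of the other sign and $V_F$ is symplectic. Put $\epsilon_F=-1$.

\medskip

$\bullet$ $F\not\cong\bD F$ and $V_{\bD F}=V_F^*$. Put $\epsilon_F=0$.

\medskip

\nt Inside $\Gamma=\Aut(E)=\prod GL(V_F)$, the isometry group $G$ is the corresponding product of orthogonal, symplectic and general linear groups. Let
$$C=\{x\in\fg^1\mid x^2=0\}.$$
The Yoneda square $x^2$ lies in the traceless part $\fg^2_0\subset\fg^2$. So by Lemma \ref{lagr}, $C$ is cut out by
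$$e=\dim\fp^0-1$$
quadrics. We do not assume that they form a regular sequence.

\begin{pro}\label{local}
The pointed stacks $(\fF_t,E)$ and $([C/G],0)$ have a common \'etale neighborhood which, on both sides, is pulled back from the good moduli space. The object corresponding to $x\in C$ has automorphism group $\Gamma_x$, once the form is forgotten.
\end{pro}

\begin{proof}
The stabilizer of $E$ in $[\fM_t/(\bZ/2)]$ is the reductive group $\widetilde\Gamma=\Gamma\rtimes\langle\tau\rangle$, where $\tau$ acts on $\Ext^1(E,E)$ by $x\mapsto-x^\dagger$. It acts on the ring $R$ of the formal miniversal deformation of $E$.

The Lie algebra $\RHom(E,E)$ is formal, because $E$ is an object on a K3 surface with no negative self-extensions and with reductive automorphism group \cite{CPZ}. So $R$ is isomorphic to the completion of $\mathrm{gr}\,R$, and $\mathrm{gr}\,R$ is the coordinate ring of
$$\widetilde C=\{x\in\Ext^1(E,E)\mid x^2=0\}.$$
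The isomorphisms inducing the identity on $\mathrm{gr}\,R$ form a torsor under a pro-unipotent group. Since $\widetilde\Gamma$ is reductive, one of them is equivariant.

By \cite[Theorem 4.19]{AHR}, the stacks $[\fM_t/(\bZ/2)]$ and $[\widetilde C/\widetilde\Gamma]$ then have a common \'etale neighborhood $[U/\widetilde\Gamma]$ with $U$ affine. Passing to fixed loci gives \'etale maps from $[U^\tau/G]$ to $\fF_t$ and to $[C/G]$. By Luna's fundamental lemma \cite[Proposition 4.13]{AHR}, after shrinking, all of these maps are pulled back from good moduli spaces. In particular they preserve stabilizers.
\end{proof}

Let $T\subset\fg^1$ be the subspace of $\Gamma$-invariant vectors, and let $\fg'$ be the intersection of $\fg^1$ with the sum of the non-trivial $\Gamma$-isotypic components of $\Ext^1(E,E)$. If $x_0\in T$, then $\tr(z[x_0,x])=\pm\tr([z,x_0]x)=0$ for all $z\in\End(E)$ and $x\in\fg^1$. So $[x_0,x]=0$, and
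$$C=T\times C',\qquad C'=C\cap\fg'.$$

\begin{defi}
The {\it weight} of $E$ is $w(E)=\dim\fg'-2e$. It is the degree of homogeneity of the Poincar\'e residue form on $C'$.
\end{defi}

\begin{ex}
If $E=F_1\oplus F_2$ with $F_1,F_2$ distinct, stable and skew, then $C'$ is a quadric cone in $m=\langle v(F_1),v(F_2)\rangle$ variables and $w(E)=m-2$. If $m$ were equal to $2$, the residue form would have a logarithmic pole on each branch.
\end{ex}

Nothing of this kind can happen:

\begin{pro}\label{weight}
If $t\ge\frac12$ and the closed point $E\in\fF_t$ is not stable, then $w(E)\ge2$.
\end{pro}

\begin{proof}
The $\Gamma$-invariant part of $\Ext^1(E,E)$ is $\bigoplus_F\Ext^1(F,F)$, and $T$ is Lagrangian in it. The list of summands computes the two eigenspaces of $\dagger$ on $\End(E)$. Together these give
$$\dim T=\sum_F\Big(\frac{v(F)^2}2+1\Big),\qquad \dim\fp^0-\dim\fg^0=\sum_F\epsilon_Fk_F.$$
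By Lemma \ref{lagr}, $\dim\fg^1=\frac12H^2+\dim\fg^0+\dim\fp^0$. Write $c_F$ for the middle component of $v(F)$. Then $H^2=\sum k_F\,H\cdot c_F$ and $m_F=H\cdot c_F-v(F)^2$, so
$$w(E)=2+\sum_F\left[(k_F-1)\Big(\frac{H\cdot c_F}2-\epsilon_F\Big)+\Big(\frac{m_F}2-1-\epsilon_F\Big)\right].$$

If $\epsilon_F\le0$, the bracket is non-negative by Lemma \ref{connected}. If $\epsilon_F=1$, then $F$ has rank zero, so $H\cdot c_F\ge1$ and $m_F\ge3$. Both numbers are even by Corollary \ref{parity}(a). Hence $H\cdot c_F\ge2$ and $m_F\ge4$, and the bracket is again non-negative.
\end{proof}

\begin{thm}\label{canonical}
Let $t=\frac12$, or let $t\in(\frac12,a)$ be non-critical.

\smallskip

\nt {\rm (a)} The line bundle $(\det\fg[1])^{-1}$ descends to a line bundle $\cK$ on $N_t$.

\smallskip

\nt {\rm (b)} Let $W$ be a smooth projective variety, and let $f:W\to N_t$ map $W$ birationally onto the closure of a component of $N_t^s$. Then
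$$K_W=f^*\cK+R\quad\text{with}\quad R\ge0.$$
\end{thm}

\begin{proof}
(a) By \cite[Theorem 10.3]{Alp}, we must check that $G$ acts trivially on $\det\fg[1]$ at each closed point $E$. Our choice of $t$ ensures that $\Real Z_{1/2}(F)=0$ for all stable factors $F$. So the identity component of $G$ acts trivially, by Corollary \ref{parity}(b). The component group is generated by reflections $(-1,1)$ of orthogonal decompositions $E=F\oplus E'$ with $F$ stable and skew. The $(-1)$-eigenspace of such a reflection on $\fg$ is a copy of $\RHom(F,E')$. Its Euler characteristic $-m_F$ is even, by Corollary \ref{parity}(a).

\medskip

(b) A local generator $\Omega$ of $\cK$ is a holomorphic $g$-form on $N_t^s$. We claim that the measure $|\Omega|^2$ has finite mass near every point of $N_t$. This suffices, because a locally square-integrable meromorphic $g$-form on $W$ is holomorphic.

We argue by induction on $\dim\Aut(E)$, where $E$ is the closed point lying over the given point of $N_t$. There is nothing to prove if $E$ is stable. Otherwise we pass to the model $[C/G]$.

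\medskip

\nt {\it Comparison with the residue form.} At a stable point of $C$, the $e$ quadrics have independent differentials, since the only self-adjoint endomorphisms are scalars. Dividing their residue form by an invariant volume form on $G$ gives a $g$-form $\Omega_0$ on the stable locus of $C/\!/G$. It is well defined by the computation in (a).

On the chart of Proposition \ref{local}, the derived structure presents the germ $(C,0)\subset\fg^1$ by $\dim\fg^2=e+1$ equations. The last differential of $\fg$ is their Jacobian. In a local ring, two systems of $e+1$ generators of an ideal differ by an invertible matrix. So we may take the equations to be the $e$ quadrics together with $0$. The trace and the last coordinate are then nowhere vanishing functionals that kill the image of the Jacobian. On the closure of the stable locus they therefore differ by a unit. It follows that $\Omega$ is a unit multiple of $\Omega_0$ there, near $0\in C$.

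Every neighborhood of $0$ in $C$ maps onto a neighborhood of the vertex in $C/\!/G$. So it is enough to bound the mass of $|\Omega_0|^2$.

\medskip

\nt {\it Scaling.} A point of $C$ outside $T$ has a stabilizer of smaller dimension in the connected group $\Gamma$. By induction, $|\Omega_0|^2$ is locally finite at the points of $T\times(C'/\!/G)$ that are near the origin and off $T\times\{0\}$. The form $\Omega_0$ is invariant under translation in $T$ and homogeneous under scaling of $C'$. So the measure is a product, and its second factor is locally finite on $(C'/\!/G)\setminus\{0\}$.

Scaling acts on $C'/\!/G$ with positive weights. A punctured neighborhood of the vertex is thus covered by the images of one compact shell under the scalings by $2^{-j}$, for $j\ge0$. The $j$th image has $4^{-j\,w(E)}$ times the mass of the shell. The sum converges by Proposition \ref{weight}.
\end{proof}

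\section{Log Fano Blow-Ups}

Whenever the general $E_\xi$ is $t$-stable, the map $\xi\mapsto E_\xi$ is a birational map from $\bP^g$ to a component of $N_t^s$. Theorem \ref{canonical} then applies to any resolution of this map. The proof of Theorem \ref{main} has three parts.

\medskip

\nt {\bf Step 1:} The general $E_\xi$ is $t$-stable for all $t\in[\frac12,a)$.

\medskip

Granting this, choose a smooth projective variety $W$ with a birational morphism $p:W\to Y$ and a morphism $f:W\to N_{1/2}$ resolving $\xi\mapsto E_\xi$. Put $P=-f^*\cK$, so that
$$K_W+P=R\ge0.$$

\nt {\bf Step 2:} $P$ is nef and big.

\medskip

\nt {\bf Step 3:} $R$ is $p$-exceptional.

\medskip

\nt {\bf Proof of Step 1:} Suppose not. By Lemma \ref{start}, there is a largest critical value $t_0\in[\frac12,a)$ at which the general $E_\xi$ is not stable. It is then strictly $t_0$-semistable. Take a non-critical $t$ slightly larger than $t_0$, and let $f':W'\to N_t$ resolve the map from $\bP^g$.

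\medskip

We first show that through a very general point of $W'$ there is no rational curve $B$ whose general points are S-equivalent at $t_0$. Such a curve would be free, so $K_{W'}\cdot B<0$. Lift a finite cover of $B$ to a family $\cE$ in $\fF_t$. Then $\lambda_t(\cE)\ge0$ and $\lambda_{t_0}(\cE)=0$. Since $\lambda_t$ is an affine function of $t$, this gives $\lambda_{1/2}(\cE)\le0$. By Proposition \ref{GRR}, $f'^*\cK\cdot B\ge0$. Theorem \ref{canonical} then gives $K_{W'}\cdot B\ge0$, which is absurd.

\medskip

Let $\fF^0$ be the irreducible component of $\fF_{t_0}$ in which the objects $E_\xi$ are dense. Choose a closed point $E\in\fF^0$ with $\dim\Aut(E)$ minimal. It is not stable, because stability is open. In the model of Proposition \ref{local}, take an irreducible component $T\times C^0$ of $C$ corresponding to $\fF^0$.

Every $G$-orbit of a point of $C^0$ has $0$ in its closure. Otherwise $G\cdot C^0$ would contain non-zero closed orbits arbitrarily close to $0$. These would give closed points of $\fF^0$ with smaller automorphism groups.

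Let $(x_0,x)\in T\times C^0$ be very general. The points $(x_0,ux)$, for $u\in\bC^*$, lie over a single point of the good moduli space, so they give S-equivalent objects. By the first part of the proof, this family is constant. Thus scaling preserves the general $G$-orbit. In particular, there are a one-parameter subgroup $\gamma$ of $G$ and an integer $b>0$ with
$$\gamma(u)\,x=u^b\,x.$$

Let $\bG_m$ act on $\fg^j$ by $u^{bj}\gamma(u)^{-1}$. The complex
$$\fg^0\xrightarrow{[x,-]}\fg'\xrightarrow{[x,-]}\fg^2_0$$
is equivariant. The object defined by $(x_0,x)$ is simple, so the complex has cohomology only in the middle, where it is the normal space in $C^0$ to the orbit of $x$. The action on this normal space is trivial, because $\bG_m$ preserves the general orbit and $x$ is general. Taking determinants and using Corollary \ref{parity}(b), we find:
$$b\cdot w(E)=4\sum_j j\,\Real Z_{1/2}(E_j)=4\sum_j\Real Z_{1/2}(E_{\ge j}).$$
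Here $E=\bigoplus E_j$ is the weight decomposition for $\gamma$, and $E_{\ge j}=\bigoplus_{i\ge j}E_i$.

Now $x$ has positive weight for $\gamma$. So the object $E_\xi$ defined by $(x_0,x)$ has a filtration by subobjects with the same Mukai vectors as the $E_{\ge j}$. Each has $\Real Z_{t_0}=0$, and each has $\Real Z_t\ge0$ because $E_\xi$ is $t$-stable. Hence each has $\Real Z_{1/2}\le0$. This gives $w(E)\le0$, contradicting Proposition \ref{weight}.

\medskip

\nt {\bf Proof of Step 2:} Let $B\to W$ be a map from a smooth projective curve. After a finite base change it lifts to a family $\cE$ in $\fF_{1/2}$, and
$$P\cdot B=4\lambda_{1/2}(\cE)\ge0.$$
So $P$ is nef.

Choose stability conditions $\tau_1,\dots,\tau_k$ that are close to $\sigma_{1/2}$ and generic for $v$. We may arrange that their charges $Z^{(j)}$ agree with $Z_{1/2}$ on $v$, and that $Z_{1/2}=\sum b_jZ^{(j)}$ with all $b_j>0$. By Step 1, the general $E_\xi$ is $\tau_j$-stable. Moreover, all $\frac12$-semistable objects lie in the heart of each $\tau_j$.

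Bigness may be checked after blowing up $W$. So we may assume that $W$ maps to each $M_{\tau_j}(v)$, birationally onto its image. Let $P_j$ be the pull-back of the ample class of degree $\lambda_{\tau_j}$. It is nef and big. If $B$ passes through a general point of $W$, then after a further base change it carries $\tau_j$-semistable families $\cE_j$ with the same generic fiber as $\cE$. By Lemma \ref{least},
$$\tfrac14\,P\cdot B=\sum b_j\lambda_{\tau_j}(\cE)\ \ge\ \sum b_j\lambda_{\tau_j}(\cE_j)=\sum b_j\,P_j\cdot B.$$
So $\frac14P-\sum b_jP_j$ is pseudo-effective by \cite{BDPP}, and $P$ is big.

\medskip

\nt {\bf Proof of Step 3:} Let $B\subset Y$ be a general complete intersection curve of very ample divisors. It is transverse to $D$ and lies in the locus over which $p$ is an isomorphism.

Pull the universal extension back to $B$. At a point of $B\cap D$ lying over $y\in S$, Lemma \ref{start}(b) gives an exact sequence in $\cA$:
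$$0\to\cI_y(H)\to E_y\to Q_y\to0,\qquad \Real Z_{1/2}(Q_y)=a-\tfrac32.$$
Make an elementary modification by each of the quotients $Q_y$. The new fibers are extensions of $\cI_y(H)$ by $Q_y$, so the resulting family $\cE''$ has all of its fibers in $\cA$. Its degree is given by
$$4\lambda_{1/2}(\cE'')=\big((4a-2)h-(4a-6)D\big)\cdot B=\big((g+1)h-(g-3)D\big)\cdot B=-K_Y\cdot B.$$
Lemma \ref{least} now gives $P\cdot B\le-K_Y\cdot B$, that is, $p_*R\cdot B\le0$. Since $R$ is effective, $p_*R=0$.

\medskip

\nt {\bf Conclusion:} By Step 2 there is an effective $\bQ$-divisor $\Delta_W\sim_\bQ P$ such that $(W,\Delta_W)$ is klt. Put $\Delta_0=p_*\Delta_W$. By Step 3,
$$K_Y+\Delta_0\sim_\bQ0\qquad\text{and}\qquad p^*(K_Y+\Delta_0)=K_W+\Delta_W-R.$$
So $(Y,\Delta_0)$ is klt, and $\Delta_0$ is big. Write $\Delta_0\sim_\bQ A+\Delta_1$ with $A$ ample and $\Delta_1\ge0$. For small rational $\delta>0$, the divisor $\Delta=(1-\delta)\Delta_0+\delta\Delta_1$ is a klt boundary with $-(K_Y+\Delta)\sim_\bQ\delta A$. This proves Theorem \ref{main}. \qed

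\medskip

Corollary \ref{powers} follows. For the vanishing statement, note that $jh-kD$ is nef for $j\ge2k\ge0$ when $S$ is cut out by quadrics.

\begin{rem}
If $H=2M$, then $Z_1(\cO_S(M))=0$. The ray of stability conditions then ends at $t=1$, before it reaches $\frac12$, and our argument does not cover this case. Nor does it cover abelian surfaces. There $\td(S)=1$, and the computation of Proposition \ref{GRR} singles out $t=0$ instead.
\end{rem}

\section{Hilbert Schemes}

Fix $S$ and $n$. Choose a very ample $H\notin2\Pic(S)$ such that
$$H^2>24n\qquad\text{and}\qquad H\cdot C>8n\ \text{ for every curve } C\subset S.$$
A large odd multiple of any primitive ample class will do. For such $H$, the first $n$ walls behave exactly as they do in \cite{AB} and \cite{Ara}.

\begin{lem}\label{first}
Let $a-n\le t<a$, and suppose that $E\in\fF_t$ has a stable factor of non-zero rank. Then $t=a-d$ for an integer $d$. Moreover $E$ has exactly two stable factors $F$ and $\bD F$, with $v(F)=(1,H/2,a-d)$.
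\end{lem}

\begin{proof}
Let $F$ be a stable factor with $v(F)=(r,c,tr)$ and $r\ne0$. Then $\bD F$ is a different stable factor with the same $c$, so $0\le H\cdot c\le H^2/2$. The Hodge index theorem gives
$$2tr^2-2\le c^2\le\tfrac12H\cdot c\le\tfrac14H^2.$$
Since $2t-2\ge\frac14H^2-2n$, this forces $r=\pm1$ and $H\cdot c\ge\frac12H^2-4n>8n$.

The factors other than this pair have total degree at most $8n$. By what we have just shown they have rank zero. By Lemma \ref{connected} they would then give curves of degree at most $8n$, so there are none. Thus $c=H/2$, and the factor of rank one has the Mukai vector of some $\cI_\Sigma(H)$.
\end{proof}

For $1\le d\le n$, let $M_d$ be the moduli space of $(a-d)$-semistable objects $F$ of class $(1,H/2,a-d)$. All of them are stable, by the Lemma applied to $F\oplus\bD F$. So $M_d$ is a smooth projective hyperk\"ahler variety birational to $S^{[d]}$ \cite[Theorem 1.1]{BM2}.

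At $E=F\oplus\bD F$ we have $e=0$ and $G=\bG_m$. The local model is therefore a vector space
$$C=T\oplus V_+\oplus V_-,\qquad V_+\subset\Ext^1(\bD F,F),\quad V_-\subset\Ext^1(F,\bD F),$$
on which $G$ acts with weights $0,2,-2$. Here $\dim T=2d$. Lemma \ref{lagr} and Corollary \ref{parity}(b) give the sum and the difference of the other two dimensions, and we find:
$$\dim V_+=d,\qquad\dim V_-=g+1-3d.$$
For $t$ slightly above $a-d$, the semistable points of this model are those with non-zero component in $V_+$. For $t$ slightly below, they are those with non-zero component in $V_-$. In both cases they are stable. So crossing the wall replaces a $\bP^{d-1}$-bundle over $M_d$ by a $\bP^{g-3d}$-bundle over $M_d$, through a standard flip.

\medskip

\nt {\bf Proof of Theorem \ref{hilb}:} Start from $Y_0=\bP^g$. Suppose inductively that $Y_{d-1}$ is a smooth proper connected component of $N_t^s$ for $t$ slightly below $a-d+1$. An object can only lose stability by acquiring a stable factor of non-zero rank. So by Lemma \ref{first}, the objects of $Y_{d-1}$ remain stable until $t=a-d$.

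The $\bP^{d-1}$-bundle over $M_d$ meets $Y_{d-1}$, and is therefore contained in it. To see this, let $\xi$ be a general point in the span of $d$ general points of $S$. By Lemma \ref{start}(b), $E_\xi$ is not $(a-d)$-stable. These points $\xi$ sweep out a variety of dimension $3d-1$, since $H$ separates any $2d$ points \cite{BS}. The points of $\bP^g$ removed at earlier walls form a set of dimension at most $3d-4$. So $E_\xi$ belongs both to $Y_{d-1}$ and to the bundle.

Crossing the wall thus turns $Y_{d-1}$ into a smooth proper connected component $Y_d$ of $N_t^s$, for $t$ slightly below $a-d$. It is projective, because it maps injectively to $M_\sigma(v)$ for a nearby generic $\sigma$.

For $d=1$ the transformation is the blow-up of $S\subset\bP^g$, so $Y_1=Y$. For $d\ge2$ it is an isomorphism in codimension one. Hence $Y_n$ is rational of Picard number two. The transform on $Y_n$ of the divisor $\Delta_0$ of \S6 is again a big klt boundary that is $\bQ$-linearly equivalent to the anticanonical class. So $Y_n$ is log Fano.

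Finally, let $\iota:\Pi\hookrightarrow Y_n$ be the $\bP^{g-3n}$-bundle inserted at the last wall, with projection $q:\Pi\to M_n$. Its normal bundle $\mathcal N$ restricts to $\cO(-1)^{\oplus n}$ on the fibers. Since $n\le g-3n$, we have
$$Rq_*\Lambda^k\mathcal N=0\quad\text{for } 1\le k\le n.$$
The functor $L\iota^*\iota_*$ is an iterated extension of the functors $(-)\otimes\Lambda^k\mathcal N^*[k]$. As in \cite{BO}, it follows that
$$\iota_*q^*:\cD(M_n)\to\cD(Y_n)$$
is fully faithful. Birational projective hyperk\"ahler varieties of K3$^{[n]}$-type are derived equivalent \cite{MSYZ}, so $\cD(M_n)\cong\cD(S^{[n]})$. \qed

\end{document}
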